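\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\h}{{\cal H}}
\newcommand{\s}{{\rm S}}
\newcommand{\rr}{{\rm R}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\wt}{\widetilde}
\newcommand{\qed}{\hfill$\square$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Thermalization of Spin Chains\\ at Arbitrary Coupling and Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the exact Hamiltonian dynamics of a chain of $N$ interacting spins, each coupled to its own Ohmic thermal Bose reservoirs. The spin interaction is bounded and of finite range, but otherwise arbitrary. The couplings to the reservoirs are nonzero, independent of $N$, and of any size.

We prove that, from every initial state of the chain, the reduced density matrix converges exponentially to the reduced equilibrium state of the coupled system, and we bound the time this takes. The thermalization time is polynomial in $N$ if the spectral density has an exponential ultraviolet cutoff that falls off faster than the Boltzmann factor. For a Gaussian cutoff it is at most $N^{C\log N}$, at every positive temperature.

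The proof uses no small parameter and no master equation. It shows that a state which emits almost nothing into the reservoirs for a long time must be close to equilibrium.
\end{abstract}

\section{Introduction}

{\bf Description of the problem.} We ask how long a large quantum register takes to reach equilibrium when its coupling to the environment is held fixed. The register $\s$ is a row of $N\geq 2$ cells, each containing $m$ qubits, with Hamiltonian
\begin{equation}
H_\s=\sum_{j=1}^{N-1}h_j,\qquad \|h_j\|\leq J. \label{HS}
\end{equation}
Here $h_j$ is any self-adjoint operator on the cells $j$ and $j+1$. After grouping sites, every Hamiltonian with bounded terms of finite range on a line, a ring or a strip of fixed width has this form. Ising and Heisenberg chains are examples, with or without disorder.

Each qubit $q$ interacts with two reservoirs. We call $\mu=(q,\nu)$, $\nu=1,2$, a {\it channel}, and we let $G_\mu$ be the Pauli operator $S^z_q$ if $\nu=1$ and $S^x_q$ if $\nu=2$. The reservoir of channel $\mu$ is an infinitely extended free Bose field on $\R^3$, with dispersion $|k|$ and Hamiltonian $H_{\rr,\mu}$. The total Hamiltonian is
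\begin{equation}
H=H_\s+\sum_\mu H_{\rr,\mu}+\sum_{\mu=(q,\nu)}\lambda_\nu\, G_\mu\otimes\phi_\mu(g_\nu), \label{H}
\end{equation}
where $\phi(g)=(a^*(g)+a(g))/\sqrt2$. Initially the register is in an arbitrary state $\rhobar_0$, and the reservoirs are in equilibrium at inverse temperature $\beta\in(0,\infty)$. We write $\rhobar_t$ for the reduced density matrix of $\s$ at time $t$. We write $\rhobar_\beta$ for the restriction to $\s$ of the equilibrium (KMS) state of the {\it coupled} system.

Merkli, Berman and Sigal \cite{MBS} studied an Ising register with these two interactions, all qubits sharing one reservoir. They computed how the decay rates depend on $N$, and found that the populations relax at a rate independent of $N$. Their perturbation theory needs the couplings to be small compared with the distances between the Bohr frequencies of $H_\s$. For a typical interacting register these distances are exponentially small in $N$. When $N$ grows at fixed coupling, exponentially many resonances overlap and that theory gives no information.

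\bigskip
{\bf Discussion of main results.} In Theorem \ref{main} we show that, for all $\lambda_1,\lambda_2\neq0$, all $J$ and all initial states $\rhobar_0$,
\begin{equation}
\|\rhobar_t-\rhobar_\beta\|_1\leq e^{CN-\gamma_Nt},\qquad \gamma_N=e^{-C(\log N)^p}. \label{intro}
\end{equation}
The exponent $p\geq1$ describes the ultraviolet cutoff of the form factors: $p=1$ for an exponential cutoff and $p=2$ for a Gaussian one. The constant $C$ does not depend on $N$ or on the choice of the $h_j$.

\begin{itemize}
\item[-] {\it Thermalization time.} The register is within distance $\delta$ of equilibrium for $t\geq (CN+\log\delta^{-1})/\gamma_N$. For $p=1$ this time is polynomial in $N$. In particular, no chain \eqref{HS} can store even one classical bit for longer.

\item[-] {\it No small parameter.} The interaction $J$ and the couplings $\lambda_\nu$ may all be large compared with the temperature, and they may have any size relative to each other. Neither $\rhobar_t$ nor $\rhobar_\beta$ need be close to its weak coupling approximation.

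\item[-] {\it Resonances.} The Laplace transform $\int_0^\infty e^{-itz}(\rhobar_t-\rhobar_\beta)dt$ is analytic for ${\rm Im}\,z<\gamma_N$. So every nonzero resonance energy that contributes to the reduced dynamics has imaginary part at least $\gamma_N$, however strongly the resonances overlap.
\end{itemize}

{\bf Discussion of the method.} In the thermal representation each reservoir is a line on which bosons move to the right at unit speed, with the register at the origin. The equilibrium vector neither receives nor emits bosons. We call such a vector {\it dark}. Slow relaxation would produce a second vector, orthogonal to the first, that is almost dark for a long time.

We exclude this in three stages. First, the field emitted into a channel is the convolution of the form factor with a quantity that measures the violation of detailed balance at that spin. Inverting the convolution shows that an almost dark vector almost satisfies detailed balance at every spin. Second, such a vector is almost in equilibrium at each cell, once the cell is cut out of the chain. Third, we take two copies of the chain and exchange them one cell at a time. This shows that the vector is close to equilibrium globally. In one dimension each cut costs only a constant, so the errors of the $N$ exchanges simply add.

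\medskip\noindent
{\bf Remarks.} 1. The reservoirs in \eqref{H} are independent, so the collective coupling of \cite{MBS} is not covered. Some restriction of this kind is necessary. With a collective coupling and $H_\s=B\sum_qS_q^z$, the total spin is conserved and the register never thermalizes.

2. The constant $C$ given by the proof is large. We expect the true rate to be independent of $N$, but we do not prove this.

\medskip
{\bf Literature.} For a fixed finite system and small coupling, return to equilibrium is proved in \cite{JP1,BFS,DJ,DK}. Overlapping resonances are treated perturbatively in \cite{MS}. A single spin at arbitrary coupling, with small tunnelling, is treated in \cite{KMS}. The admissible size of the small parameter in these works depends on the system.

For chains, bounds on the thermalization time are known for Lindblad dynamics. Davies generators of commuting chains are gapped \cite{KB} and mix rapidly \cite{BCG}. Bergamaschi and Chen \cite{BC} obtain a gap for a quantum Gibbs sampler of noncommuting chains at all temperatures. The recent works \cite{SSA,CDZ,DLZ} prove efficient thermalization for system--bath models, and \cite{DLZ} treats noncommuting chains driven by ancilla qubits. To our knowledge they all proceed through a Lindblad generator describing weak coupling. We know of no published bound on the thermalization time of an interacting chain in a Hamiltonian reservoir that holds without a small parameter.

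We borrow several ideas. Incoming and outgoing subspaces come from Lax--Phillips theory \cite{LP}, which Jak\v si\'c and Pillet used in their nonperturbative study of {\it classical} open systems \cite{JP2}. Dark states of a doubled system appear, in a Markovian setting, in \cite{SRZ}. The similarity transformation $\Theta$ below leads from the Liouville operator to the non-self-adjoint generator of \cite{JP3,MBS}. Proposition \ref{prop}(c) adapts Araki's locality estimate for chains \cite{A} to unbounded couplings. The exchange of two copies is a quantum version of the canonical path argument for Glauber dynamics \cite{JS,BKMP}.

\section{Results}

The form factors enter only through the functions
$$
s_\nu(u)=\Big(\frac u2\int_{S^2}|g_\nu(u,\Sigma)|^2d\Sigma\Big)^{1/2},\qquad u>0,\quad \nu=1,2.
$$
The spectral density of a reservoir is $u\,s_\nu(u)^2$. We make two assumptions.
\begin{itemize}
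\item[{\bf (A1)}] Each $s_\nu$ extends to an even analytic function on a strip $|{\rm Im}\,u|<\tau$. On this strip $|s_\nu(u)|\leq Ce^{-a|u|}$, for some $a>\beta/2$.
\item[{\bf (A2)}] There are $p\geq1$ and $c,C>0$ such that $s_\nu(u)\geq c\,e^{-C|u|^p}$ for all real $u$.
\end{itemize}

\noindent{\bf Remarks.} 1. Condition (A1) combines translation analyticity, as used in \cite{MBS}, with ultraviolet decay. Condition (A2) says that the reservoirs are Ohmic and couple at all frequencies.

2. The form factor $g(k)=|k|^{-1/2}e^{-|k|^2}$ of \cite{MBS} satisfies both conditions at every temperature, with $p=2$. For any $p>1$, so does $s(u)=\exp(-(1+u^2)^{p/2})$.

3. The choice $s(u)=1/\cosh(au)$ gives $p=1$. It requires $a>\beta/2$. This relates the temperature to the cutoff, but does not restrict $\beta J$ or the couplings.

\medskip
Let $\omega_\beta$ be the KMS state of the coupled system, and let $A(t)$ be the Heisenberg evolution of a register observable $A$.

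\begin{theorem}[Thermalization time]\label{main}
Assume {\rm (A1)} and {\rm (A2)}, and let $\lambda_1,\lambda_2\neq0$. There is a constant $C$, depending only on $\beta,\lambda_1,\lambda_2,J,m,s_1,s_2$, such that the following holds with $\gamma_N=e^{-C(\log N)^p}$. For every $N\geq2$, every Hamiltonian \eqref{HS}, every density matrix $\rhobar_0$ and all $t\geq0$,
\begin{equation}
\|\rhobar_t-\rhobar_\beta\|_1\leq e^{CN-\gamma_Nt}. \label{m1}
\end{equation}
Moreover, for all operators $A,B$ of the register,
\begin{equation}
|\omega_\beta(A(t)B)-\omega_\beta(A)\omega_\beta(B)|\leq CN\|A\|\,\|B\|\,e^{-\gamma_Nt}. \label{m2}
\end{equation}
\end{theorem}

\section{Proofs}

From now on $C$ and $c$ denote positive constants that depend only on the data listed in Theorem \ref{main}. Their values may change from line to line.

\subsection{Proof of Theorem \ref{main}}

We set up the representation and state two auxiliary results. Proposition \ref{prop} controls the Dyson series and is proved in Appendix \ref{app}. Theorem \ref{dark} is the main estimate and is proved in Section \ref{sdark}. We then deduce Theorem \ref{main} from them.

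\medskip
{\bf Representation.} For a channel $\mu=(q,\nu)$ put
$$
\widehat w(u)=|\lambda_\nu|\,s_\nu(u)\Big(\frac{u}{1-e^{-\beta u}}\Big)^{1/2},\qquad
w(x)=\int_\R \widehat w(u)e^{iux}\frac{du}{\sqrt{2\pi}},\qquad \wt w(x)=w(-x).
$$
We omit the index $\mu$ when a single channel is considered. Fix $R$ with $\beta/2<R<a$. By (A1), $\widehat w$ is analytic and $O((1+|u|)^{1/2}e^{-a|u|})$ in a strip. Also $\widehat w(-u)=e^{-\beta u/2}\widehat w(u)$. Shifting the contour of integration gives
\begin{equation}
|w(x+z)|+|\wt w(x+z)|\leq Ce^{-c|x|}\quad (x\in\R,\ |z|\leq R),\qquad \wt w(x-i\beta/2)=w(x). \label{w}
\end{equation}

The Hilbert space is $\h=\h_1\otimes\cdots\otimes\h_N$. The factor $\h_j$ is the space of Hilbert--Schmidt operators on cell $j$, tensored with one Fock space over $L^2(\R,dx)$ for each of the $2m$ channels of that cell. Register operators act by left multiplication. For self-adjoint $A$, we write $\wt A$ for right multiplication by $A$. The vector $\Omega_0$ is the normalized identity matrix tensored with all vacua. The free field generator $L_\rr$ translates the bosons:
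$$a_\mu(x)e^{-itL_\rr}=e^{-itL_\rr}a_\mu(x-t).$$
Set
$$
\Phi_\mu(z)=a_\mu^*(w(\cdot+z))+a_\mu(w(\cdot+\bar z)),\qquad V(z)=H_\s+\sum_\mu G_\mu\Phi_\mu(z).
$$
Define $\wt\Phi_\mu(z)$ and $\wt V(z)$ in the same way, using $\wt w$, $\wt H_\s$ and $\wt G_\mu$. The function $\widehat w(u)\widehat w(-u)$ is even, so $\Phi_\mu(z)$ commutes with $\wt\Phi_\mu(z')$, and $V(z)$ commutes with $\wt V(z')$. The Liouville operator is
$$L=L_\rr+V(0)-\wt V(0).$$
Let $\Gamma(z)$ and $\wt\Gamma(z)$ be the Dyson series that solve
$$
\partial_z\Gamma=i\Gamma\, V(z),\qquad \partial_z\wt\Gamma=-i\wt\Gamma\,\wt V(z),\qquad \Gamma(0)=\wt\Gamma(0)=1,
$$
and put $\Theta=\wt\Gamma(-i\beta/2)$.

This is the Araki--Woods representation in the form of \cite{JP1}, restricted to the modes that couple to the register. We use two standard facts, valid at any coupling \cite{JP1,DJ,DJP}.
\begin{itemize}
\item[-] $L$ is essentially self-adjoint, and $e^{itL}=\Gamma(t)\wt\Gamma(t)e^{itL_\rr}$. With $A(t)=e^{itL}Ae^{-itL}$ and $\psi_0=\rhobar_0^{1/2}\otimes{\rm vacuum}$, we have ${\rm Tr}(\rhobar_tA)=\langle\psi_0,A(t)\psi_0\rangle$.
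\item[-] The state $\omega_\beta$ is represented by $\Omega=Z^{-1}\Theta\Omega_0$, where $Z=\|\Theta\Omega_0\|$, and $L\Omega=0$. (This is Araki's perturbed KMS vector $Z^{-1}\Gamma(i\beta/2)\Omega_0$, written after applying the modular conjugation, which leaves it fixed.)
\end{itemize}

{\bf Regular vectors and local series.} For $r\geq0$, let $P_r^+$ project onto the vectors with no boson in $x>r$, in any channel. Let $P^-_r$ do the same for $x<-r$, and put $P_r=P_r^+P_r^-$. For $K>0$ define
$$
\|\psi\|_K=\sup_{n\geq0}\ \mathop{\rm ess\,sup}_{\mu_i,\,x_i}\ K^{-n}\|a_{\mu_1}(x_1)\cdots a_{\mu_n}(x_n)\psi\| .
$$
We fix $K_0=2\max_\mu\|w_\mu\|_{L^1}$ and write $\|\cdot\|_*=\|\cdot\|_{2K_0}$.

A {\it monomial} is an operator $Y$ on the Hilbert--Schmidt space of the register, times a product of fields $\Phi_\mu(z)$, $\wt\Phi_\mu(z)$ with $|z|\leq R$. Its weight is $\|Y\|$. Its degree is $(n_1,\ldots,n_N)$, where $n_j$ counts the fields belonging to cell $j$. A {\it series} is a sum or integral of monomials. A power series in $X_1,\ldots,X_N$ is a {\it majorant} of it if the total weight of the monomials of each degree is at most the coefficient of $X_1^{n_1}\cdots X_N^{n_N}$. Majorants multiply under products and are unchanged under adjoints. For example, $\Theta^{\pm1}$ have the majorant
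\begin{equation}
\exp\Big(C\sum_{i=1}^N(1+X_i)\Big). \label{global}
\end{equation}
We call a series {\it local at $j$} if it has a majorant
\begin{equation}
C\sum_{k\geq0}\frac{C^k}{k!}\exp\Big(C\sum_{|i-j|\leq k+1}X_i\Big). \label{local}
\end{equation}
By the binomial theorem, a product of two series local at $j$ is local at $j$.

Let $\Theta_j$ be defined like $\Theta$, with all terms involving cell $j$ deleted from $\wt V$. These are the terms $\wt h_{j-1}$, $\wt h_j$ and the couplings of that cell. Put
$$
E_j=\Theta_j\Theta^{-1},\qquad G_\mu(z)=\Gamma(z)G_\mu\Gamma(z)^{-1},\qquad \wt G_\mu(z)=\wt\Gamma(z)\wt G_\mu\wt\Gamma(z)^{-1}.
$$

\begin{proposition}\label{prop}
{\rm (a)} For all $t\in\R$, $r\geq0$ and $\psi,\xi\in\h$,
$$
\|e^{-itL}\psi\|_*\leq\|\psi\|_{K_0},\qquad \|P_re^{-2irL}P_r\xi\|_{K_0}\leq\|\xi\|,\qquad \|\Omega\|_{K_0}\leq1 .
$$
{\rm (b)} If $E$ is local at some cell, then $\|E\psi\|\leq C\|\psi\|_*$. If $E$ has the majorant \eqref{global}, then $\|E\psi\|\leq e^{CN}\|\psi\|_*$.

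\noindent
{\rm (c)} The series $E_j$ and $E_j^{-1}$ are local at $j$. So are $G_\mu(z)$ and $\wt G_\mu(z)$, for $|z|\leq R$ and $\mu$ a channel of cell $j$.
\end{proposition}

All the series converge absolutely on an invariant domain that contains every $\psi$ with $\|\psi\|_*<\infty$ (see Appendix \ref{app}). Identities between series are understood on this domain.

\medskip
{\bf Incoming and outgoing projections.} The projection $Q^+_t$ below means that no boson is emitted before time $t$. The projection $Q_t^-$ means that no boson arrives after time $t$.

\begin{lemma}\label{Q}
There are orthogonal projections $Q_t^\pm$, $t\in\R$, with $Q^+_t$ decreasing and $Q^-_t$ increasing in $t$, such that
$$Q_t^\pm\Omega=\Omega,\qquad e^{isL}Q^\pm_te^{-isL}=Q^\pm_{t+s}.$$
Moreover, for $r\geq0$ and a suitable $\eta(r)=CNe^{-cr}$,
\begin{equation}
\|Q^+_{-r}-P_r^+\|\leq\eta(r),\quad \|Q^-_r-P_r^-\|\leq\eta(r),\quad \|[Q_t^+,Q^-_{t+r}]\|\leq4\eta(r/2). \label{Qest}
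\end{equation}
\end{lemma}

{\it Proof.} A field with test function supported in $x\leq r$ commutes with $P_r^+$. If $f$ is supported in $x>r$, then
$$[a^*(f)+a(f),P_r^+]=a^*(f)P_r^+-P_r^+a(f),$$
which has norm at most $2\|f\|_{L^2}$. The same argument applies to $P_r^-$. By \eqref{w}, $\|[V(0)-\wt V(0),P_r^\pm]\|\leq CNe^{-cr}$.

Next, $e^{\pm isL_\rr}P^\pm_{r+s}e^{\mp isL_\rr}=P_r^\pm$. So Duhamel's formula, as a form on finite particle vectors, gives
$$
\|e^{\pm isL}P^\pm_{r+s}e^{\mp isL}-P_r^\pm\|\leq\int_r^\infty CNe^{-cx}dx=:\eta(r),\qquad s\geq0 .
$$
Hence the norm limits $Q_t^\pm=\lim_{s\to\infty}e^{\pm isL}P^\pm_{s\mp t}e^{\mp isL}$ exist. They are projections, they are monotone and covariant, and they satisfy the first two bounds in \eqref{Qest}. They fix $\Omega$, because $L\Omega=0$ and $P_s^\pm\to1$ strongly. By covariance, the commutator in \eqref{Qest} has the same norm as $[Q^+_{-r/2},Q^-_{r/2}]$. Its bound follows from $[P^+_{r/2},P^-_{r/2}]=0$. \qed

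\medskip
Let $\kappa(t)\leq 1$ be the norm of $Q_t^+Q_0^-$ on $\Omega^\perp$. By covariance, the norm of $Q^+_tQ^-_s$ on $\Omega^\perp$ is $\kappa(t-s)$.

\begin{theorem}[No second dark vector]\label{dark}
Given $T_0$, there is a $C$ with the following property. For every $N\geq2$ there is an integer $T$ such that
$$
\max\{N,T_0\}\leq T\leq e^{C(\log N)^p}\qquad\mbox{and}\qquad \kappa(2T)\leq1-T^{-8}.
$$
\end{theorem}

{\bf Exponential decay of $\kappa$.} Let $t>2T$. We have $Q_t^+=Q_t^+Q_{2T}^+$, and we insert the increments of $Q^-$ between these two factors:
$$
Q_t^+Q_0^-=Q_t^+Q^-_{3T}\,Q^+_{2T}Q_0^-+\sum_{\ell\geq T}Q_t^+Q^-_{2T+\ell+1}\,(1-Q^-_{2T+\ell})Q^+_{2T}Q_0^- .
$$
Since $Q_0^-=Q^-_{2T+\ell}Q_0^-$, \eqref{Qest} gives $\|(1-Q^-_{2T+\ell})Q^+_{2T}Q_0^-\|\leq4\eta(\ell/2)$. This justifies the expansion and shows that
\begin{equation}
\kappa(t)\leq(1-T^{-8})\,\kappa(t-3T)+4\sum_{\ell\geq T}\eta(\ell/2)\,\kappa(t-2T-\ell-1). \label{renewal}
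\end{equation}
Put $\gamma=T^{-10}$. Since $T\geq N$, we can choose $T_0$ so large that
$$
(1-T^{-8})e^{3\gamma T}+4\sum_{\ell\geq T}\eta(\ell/2)e^{\gamma(2T+\ell+1)}\leq1 .
$$
The bound $\kappa(t)\leq e^{-\gamma(t-2T)}$ is trivial for $t\leq2T$. If it holds for $t\leq t_0$, where $t_0\geq 2T$, then by \eqref{renewal} it holds for $t\leq t_0+3T$. Thus $\kappa(t)\leq2e^{-\gamma t}$ for all $t$.

Now use $Q^+_{-r}e^{-itL}Q_r^-=e^{-itL}Q^+_{t-r}Q^-_r$ with $r=t/4$. For any $\xi,\zeta\in\h$ we obtain
\begin{align}
|\langle\xi,e^{-itL}\zeta\rangle-\langle\xi,\Omega\rangle\langle\Omega,\zeta\rangle|\leq{}&2e^{-\gamma t/2}\|\xi\|\,\|\zeta\|+\|(1-Q^+_{-r})\xi\|\,\|\zeta\|\nonumber\\
&+\|\xi\|\,\|(1-Q_r^-)\zeta\|. \label{decay}
\end{align}

{\bf End of the proof.} A register operator $A$ commutes with $P_r^\pm$. By Lemma \ref{Q}, both $\|(1-Q^+_{-r})A\Omega\|$ and $\|(1-Q_r^-)A\Omega\|$ are therefore at most $2\eta(r)\|A\|$. For $T_0$ large we have $\eta(t/4)\leq CNe^{-\gamma t/2}$. Taking $\xi=A^*\Omega$ and $\zeta=B\Omega$ in \eqref{decay} proves \eqref{m2}.

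For \eqref{m1}, write $\psi_0=\wt B\Omega_0$ with $B=2^{mN/2}\rhobar_0^{1/2}$. Recall that $\Omega_0=Z\Theta^{-1}\Omega$. The operator $A(t)=\Gamma(t)A\Gamma(t)^{-1}$ commutes with $\wt B$ and $\Theta^{-1}$, so
$$
{\rm Tr}(\rhobar_tA)=\langle e^{-itL}\zeta,A\Omega\rangle,\qquad \zeta=Z(\Theta^{-1})^*\wt B\psi_0 .
$$
The choice $A=1$ gives $\langle\zeta,\Omega\rangle=1$. The vectors $\Omega_0$ and $\wt B\psi_0$ contain no bosons, so Proposition \ref{prop}(b) gives $Z\leq e^{CN}$ and $\|\zeta\|\leq e^{CN}$.

By \eqref{w}, the commutator $[a_\mu(x),(\Theta^{-1})^*]$ is $e^{-c|x|}$ times a series with a majorant \eqref{global}. Hence
$$
\|(1-P_r^-)\zeta\|^2\leq\sum_\mu\int_{-\infty}^{-r}\|a_\mu(x)\zeta\|^2dx\leq e^{CN}e^{-cr},
$$
and so $\|(1-Q_r^-)\zeta\|\leq e^{CN}e^{-cr}$. Taking $\xi=A\Omega$ in \eqref{decay} gives
$$|{\rm Tr}(\rhobar_tA)-\omega_\beta(A)|\leq\|A\|e^{CN-\gamma t/2}.$$
Since $\gamma/2\geq e^{-C(\log N)^p}$, this proves Theorem \ref{main}. \qed

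\subsection{Proof of Theorem \ref{dark}}\label{sdark}

Put $\vartheta=(R-\beta/2)/2$ and $\Lambda=M\log N$. The large constant $M$ is fixed at the end, and the constants $C,c$ in the estimates below do not depend on it. Let $w_*$ be the minimum of $1$ and of all $\widehat w_\mu(u)$ with $|u|\leq2\Lambda$. By (A2), $w_*\geq e^{-C\Lambda^p}$. So there is a constant $C_1\geq1$ such that
\begin{equation}
T:=\lceil e^{C_1\Lambda^p}\rceil\geq\Lambda w_*^{-3}e^{\vartheta\Lambda}. \label{T}
\end{equation}
Set $r=\Lambda^{p+1}$. For $M$ large, uniformly in $N\geq2$, we have
$$T\geq\max\{N,T_0,8r\},\qquad \eta(r)\leq T^{-4},$$
and each of the terms $e^{-cr}$ occurring below is at most $1/T$. We suppose that $\kappa(2T)>1-T^{-8}$ and derive a contradiction.

\medskip
{\bf Step 1: a regular, almost dark vector.} By assumption there is a unit vector $\xi\perp\Omega$ with $Q^-_{-T}\xi=\xi$ and $\|(1-Q_T^+)\xi\|\leq\sqrt2\,T^{-4}$. For $|t|\leq T$ we have $Q^+_{t-r}\geq Q_T^+$ and $Q^-_{t+r}\geq Q^-_{-T}$. Lemma \ref{Q} therefore gives
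$$\|(1-P_r)e^{-itL}\xi\|\leq2\eta(r)+\sqrt2\,T^{-4}\leq4T^{-4}.$$
Define
$$
\psi=P_re^{-2irL}P_re^{2irL}\xi,\qquad \psi(t)=e^{-itL}\psi .
$$
Then $\|\psi-\xi\|\leq8T^{-4}$ and $P_r\psi=\psi$. Using also Proposition \ref{prop}(a), we get
\begin{equation}
\|\psi(t)\|_*\leq1\quad(t\in\R),\qquad \|(1-P_r)\psi(t)\|\leq12T^{-4}\quad(|t|\leq T). \label{psi}
\end{equation}

{\bf Step 2: a transport equation.} Fix a channel. Define
\begin{align}
D&=\Theta(G-\wt G)\Theta^{-1}=G-\wt G(-i\beta/2),\nonumber\\
b(x)&=\Theta a(x)\Theta^{-1}=a(x)+\int_0^{\beta/2}\wt w(x-i\sigma)\,\wt G(-i\sigma)\,d\sigma. \label{b}
\end{align}
The last identity follows by integrating $\partial_z(\wt\Gamma a(x)\wt\Gamma^{-1})=i\wt w(x+z)\wt G(z)$ from $0$ to $-i\beta/2$. The operator $D$ annihilates $\Omega$; this is the KMS condition for $G$. We study
$$
d(t)=e^{itL}D\psi(t),\qquad v(t,x)=e^{itL}b(x)\psi(t).
$$

Let $F(t)=e^{itL}G\psi(t)$ and $\wt F(t)=e^{itL}\wt G\psi(t)$. For real $s$ with $|s|<R$ we have $\wt F(t+s)=e^{itL}\wt G(s)\psi(t)$. By Proposition \ref{prop} and \eqref{psi}, the right side is analytic and bounded by $C$ in the complex disc $|s|<R$. The same holds for $F$. So $F$ and $\wt F$ extend analytically to the strip $|{\rm Im}\,t|<R$, where they are bounded by $C$. Consequently $d(t)=F(t)-\wt F(t-i\beta/2)$ is analytic and bounded by $C$ for $|{\rm Im}\,t|<2\vartheta$.

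We claim that for $t'<t$ and almost every $y$,
\begin{equation}
v(t,t-y)-v(t',t'-y)=-i\int_{t'}^tw(s-y)\,d(s)\,ds. \label{transport}
\end{equation}
Indeed, the pull-through formula \eqref{pull} gives
$$
\Big[e^{isL}a(s-y)\psi(s)\Big]_{s=t'}^{s=t}=-i\int_{t'}^t\big(w(s-y)F(s)-\wt w(s-y)\wt F(s)\big)ds .
$$
Apply Cauchy's theorem to $\wt w(z-y)\wt F(z)$ on the rectangle with corners $t'$, $t$, $t-i\beta/2$ and $t'-i\beta/2$. By \eqref{w}, the integrand on the lower side is $w(s-y)\wt F(s-i\beta/2)$. The two vertical sides supply the integral term of \eqref{b} at the times $t$ and $t'$. This proves \eqref{transport}.

Now let $|t|\leq T$, and let $I$ be an interval contained in $\{r\leq|x|\leq2T\}$. Let ${\cal N}_I$ count the bosons of our channel in $I$. Then ${\cal N}_IP_r=0$, and by \eqref{psi}
$$\|{\cal N}_I\psi(t)\|^2\leq(2K_0)^4|I|^2+(2K_0)^2|I|\leq CT^2 .$$
It follows that
$$
\int_I\|a(x)\psi(t)\|^2dx=\langle(1-P_r)\psi(t),{\cal N}_I\psi(t)\rangle\leq CT^{-3}.
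$$
By \eqref{w} and Proposition \ref{prop}, $\|(b(x)-a(x))\psi(t)\|\leq Ce^{-c|x|}$. The Cauchy--Schwarz inequality now gives
\begin{equation}
\int_I\|v(t,x)\|\,dx\leq C/T. \label{vsmall}
\end{equation}

{\bf Step 3: approximate detailed balance.} We show that
\begin{equation}
\|d(t)\|\leq Ce^{-\vartheta\Lambda}\qquad\mbox{for }|t|\leq T/4. \label{dsmall}
\end{equation}
Let $k(y)=\int_\R w(s-y)d(s)ds$, that is, $k=\wt w*d$. This function is bounded by $C$. Use \eqref{transport} with the times $-T$ and $T$. For $|y|\leq T-r$, both positions $\pm T-y$ lie in $\{r\leq|x|\leq2T\}$. The part of $k(y)$ coming from $|s|>T$ is at most $Ce^{-c(T-|y|)}$. So \eqref{vsmall} yields
\begin{equation}
\int_{|y|\leq T-r}\|k(y)\|\,dy\leq C/T. \label{ksmall}
\end{equation}

Fix a smooth function $\chi$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $f_1$ and $f_2$ be the convolution kernels with Fourier multipliers
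$$
\frac{\chi(u/\Lambda)}{\sqrt{2\pi}\,\widehat w(-u)}\qquad\mbox{and}\qquad\frac{1-\chi(u/\Lambda)}{\cosh(\vartheta u)} .
$$
The first two derivatives of $\widehat w$ are bounded, by (A1). Integrating by parts twice, we find
$$
|f_1(y)|\leq\frac{C\Lambda w_*^{-3}}{1+y^2},\qquad \|f_2\|_{L^1}\leq Ce^{-\vartheta\Lambda}.
$$
Put $d_1(t)=\frac12(d(t+i\vartheta)+d(t-i\vartheta))$. By the Poisson formula for a strip, $d$ is the convolution of $d_1$ with the integrable kernel whose multiplier is $1/\cosh(\vartheta u)$. Therefore
$$d=f_1*k+f_2*d_1 .$$
The second term is at most $Ce^{-\vartheta\Lambda}$. In the first term, evaluated at $|t|\leq T/4$, we use \eqref{ksmall} for $|y|\leq T-r$. For the other $y$ we have $|t-y|\geq T/2$, and we use the decay of $f_1$. Both parts are at most $C\Lambda w_*^{-3}/T$. By \eqref{T}, this proves \eqref{dsmall}.

Next apply \eqref{transport} with the times $-2r$ and $0$:
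$$v(0,x)=v(-2r,x-2r)-i\int_{-2r}^0w(s+x)d(s)ds .$$
For $|x|\leq r$, the first term is controlled by \eqref{vsmall} and the second by \eqref{dsmall}. We conclude that in every channel
\begin{equation}
\|D\psi\|+\int_{-r}^r\|b(x)\psi\|\,dx\leq Cre^{-\vartheta\Lambda}. \label{both}
\end{equation}

{\bf Step 4: equilibrium at one cell.} Let $\Pi_j$ project the factor $\h_j$ onto the identity matrix of cell $j$ tensored with its vacua. For the channels $\mu$ of this cell, the operators $G_\mu\wt G_\mu$ are commuting involutions. On the matrices of the cell, their only joint fixed vectors are the multiples of the identity. Since $(1-G_\mu\wt G_\mu)/2=(G_\mu-\wt G_\mu)^2/4$, we have the form inequality
$$
1-\Pi_j\leq\sum_{\mu\ {\rm in\ cell}\ j}\Big(\tfrac14(G_\mu-\wt G_\mu)^2+\int_\R a_\mu^*(x)a_\mu(x)dx\Big).
$$
The series $\Theta_j$ does not act on $\h_j$. Hence $(G_\mu-\wt G_\mu)E_j=E_jD_\mu$ and $a_\mu(x)E_j=E_jb_\mu(x)$ for these channels, and
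$$
\|(1-\Pi_j)E_j\psi\|^2\leq\sum_{\mu\ {\rm in\ cell}\ j}\Big(\|E_jD_\mu\psi\|^2+\int_\R\|E_jb_\mu(x)\psi\|^2dx\Big).
$$

The operator $E_j$ may be unbounded, so we use the inequality
\begin{equation}
\|E\zeta\|^2\leq\|\zeta\|\,\|E^*E\zeta\|. \label{interp}
\end{equation}
We have $\|a_\mu(x)\psi\|_*\leq2K_0$ for almost every $x$, and products of series local at $j$ are local. So Proposition \ref{prop} bounds $\|E_j^*E_jD_\mu\psi\|$ and $\|E_j^*E_jb_\mu(x)\psi\|$ by $C$. For $|x|>r$ we have $a_\mu(x)\psi=0$, and then \eqref{b} gives $\|E_jb_\mu(x)\psi\|\leq Ce^{-c|x|}$. Combining these bounds with \eqref{both} and \eqref{interp}, we obtain
\begin{equation}
\|(1-\Pi_j)E_j\psi\|^2\leq Cre^{-\vartheta\Lambda}. \label{cell}
\end{equation}
For comparison, $E_j\Omega=Z^{-1}\Theta_j\Omega_0$ lies exactly in the range of $\Pi_j$. By Proposition \ref{prop}, $\|E_j\Omega\|\leq C$.

\medskip
{\bf Step 5: exchanging two copies.} On $\h\otimes\h$, let $U_j$ exchange the two copies of $\h_j$, and let $U_{\leq n}=U_1\cdots U_n$. Define
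$$
W_n=(\Theta\otimes\Theta)\,U_{\leq n}\,(\Theta\otimes\Theta)^{-1},\qquad 0\leq n\leq N .
$$
Then $W_0=1$ and $W_N(\psi\otimes\Omega)=\Omega\otimes\psi$.

Deleting cell $j$ disconnects the chain. So $\Theta_j$ is the product of a series on the cells $i<j$ and a series on the cells $i>j$. It follows that $\Theta_j\otimes\Theta_j$ commutes with both $U_{\leq j-1}$ and $U_{\leq j}$. With ${\bf E}_j=E_j\otimes E_j$, we thus have $W_n={\bf E}_j^{-1}U_{\leq n}{\bf E}_j$ for $n=j-1$ and for $n=j$. Summing the differences $W_j-W_{j-1}$ gives
\begin{equation}
\Omega\otimes\psi-\psi\otimes\Omega=\sum_{j=1}^N{\bf E}_j^{-1}\zeta_j,\qquad \zeta_j=(U_{\leq j}-U_{\leq j-1})\,{\bf E}_j(\psi\otimes\Omega). \label{tele}
\end{equation}
The operator $U_j$ is the identity on the range of $\Pi_j\otimes\Pi_j$. By Step 4,
$$
\|\zeta_j\|\leq2\|(1-\Pi_j)E_j\psi\|\,\|E_j\Omega\|\leq C(re^{-\vartheta\Lambda})^{1/2}.
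$$

Regard the two copies as a single chain with doubled cells, and let $U$ be $U_{\leq j}$ or $U_{\leq j-1}$. Conjugation by $U$ preserves weights and degrees, so the series $({\bf E}_j^{-1})^*{\bf E}_j^{-1}U{\bf E}_jU^{-1}$ is local at $j$. Moreover $\|U(\psi\otimes\Omega)\|_*\leq1$. Proposition \ref{prop}(b) gives $\|({\bf E}_j^{-1})^*{\bf E}_j^{-1}\zeta_j\|\leq C$. We now apply \eqref{interp} to each term of \eqref{tele}:
\begin{equation}
\sqrt2\,\|\psi-\langle\Omega,\psi\rangle\Omega\|=\|\Omega\otimes\psi-\psi\otimes\Omega\|\leq CN(re^{-\vartheta\Lambda})^{1/4}. \label{final}
\end{equation}

For $M\geq8/\vartheta$, the right side of \eqref{final} is at most $C\Lambda^{(p+1)/4}e^{-\vartheta\Lambda/8}$. Since $\Lambda\geq M\log2$, we can fix $M$, independently of $N$, so that this is less than $1/2$. But $\xi$ is a unit vector orthogonal to $\Omega$, so the left side is at least $\sqrt2(1-8T^{-4})>1$. This contradiction proves $\kappa(2T)\leq1-T^{-8}$. With $M$ fixed, \eqref{T} gives $T\leq e^{C(\log N)^p}$. \qed

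\appendix

\section{Dyson series and proof of Proposition \ref{prop}}\label{app}

Let ${\cal D}$ be the space of vectors $\psi$ such that
$$\|a^\#(f_1)\cdots a^\#(f_n)\psi\|\leq C_\psi^{\,n+1}\sqrt{n!}$$
for all $n$, all choices of creation and annihilation operators, and all test functions with $\|f_i\|_{L^1}+\|f_i\|_{L^2}\leq1$. This space contains the finite particle vectors. By \eqref{wick} below, it contains every $\psi$ with $\|\psi\|_*<\infty$.

For fixed $N$, the $n$-th term of a Dyson series has at most $n$ fields and total weight at most ${\rm const}^n/n!$. So the series $\Gamma(z)^{\pm1}$, $\wt\Gamma(z)^{\pm1}$ and their adjoints converge absolutely on ${\cal D}$, are analytic in $z$ for $|{\rm Im}\,z|<a$, and leave ${\cal D}$ invariant. The group $e^{itL_\rr}$ also leaves ${\cal D}$ invariant. This justifies multiplying and rearranging the series on ${\cal D}$. Identities involving $a_\mu(x)$ hold after smearing with $f\in L^1\cap L^2$, and hence for almost every $x$ on the vectors used above.

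\medskip
{\bf Proof of (a).} Put $Y_\mu(x)=w_\mu(x)G_\mu-\wt w_\mu(x)\wt G_\mu$, so that $\int\|Y_\mu(x)\|dx\leq K_0$. The canonical commutation relations give the pull-through formula
\begin{equation}
a_\mu(x)e^{-itL}=e^{-itL}a_\mu(x-t)-i\int_0^te^{-i(t-s)L}\,Y_\mu(x-t+s)\,e^{-isL}ds. \label{pull}
\end{equation}
We pull $n$ annihilation operators through $e^{-itL}$, using that they commute with the $Y_\mu$. The result is a sum over the subsets $I\subset\{1,\ldots,n\}$. The term for $I$ is a time-ordered integral of unitaries and of the factors $Y_{\mu_i}$, $i\in I$, applied after $\prod_{i\notin I}a_{\mu_i}(x_i-t)$. That integral has norm at most $K_0^{|I|}$. Hence
\begin{equation}
\Big\|\prod_{i=1}^na_{\mu_i}(x_i)\,e^{-itL}\psi\Big\|\leq\sum_IK_0^{|I|}\Big\|\prod_{i\notin I}a_{\mu_i}(x_i-t)\,\psi\Big\|. \label{iter}
\end{equation}
The right side is at most $(2K_0)^n\|\psi\|_{K_0}$, which is the first bound.

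For the second bound, note that $a_\mu(x)P_r$ equals $P_ra_\mu(x)$ for $|x|<r$ and vanishes for $|x|>r$. So we may assume $|x_i|<r$ for all $i$. Then $a_{\mu_i}(x_i-2r)P_r=0$. In \eqref{iter} with $t=2r$ and $\psi=P_r\xi$, only the term $I=\{1,\ldots,n\}$ remains. This proves the bound for finite particle vectors $\xi$. It extends to all $\xi$, because the unit ball of $\|\cdot\|_{K_0}$ is closed in $\h$ by Fatou's lemma.

The third bound follows in the same way, since $P_re^{-2irL}P_r\Omega\to\Omega$ as $r\to\infty$. \qed

\medskip
{\bf Proof of (b).} Let ${\cal M}$ be a product of fields of degree $(n_1,\ldots,n_N)$. We expand ${\cal M}^*{\cal M}$ in normal ordered products by Wick's theorem. Contractions occur only within a cell. For a cell with $2n$ fields, the number of terms is at most
$$
\sum_k\binom{2n}{2k}(2k-1)!!\;2^{2n-2k}\leq18^n\,n! .
$$
All test functions have $L^1$ and $L^2$ norms at most $C$, by \eqref{w}. So each contraction is at most $C$. The expectation in $\psi$ of a normal ordered product of $\ell$ factors is at most $C^\ell\|\psi\|_*^2$. Therefore
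\begin{equation}
\|{\cal M}\psi\|\leq\|\psi\|_*\prod_{i=1}^NC^{n_i}\sqrt{n_i!}. \label{wick}
\end{equation}
To bound a series we may thus replace each $X_i^n$ in its majorant by $C^n\sqrt{n!}$. This turns every factor $e^{CX_i}$ into a finite constant $C'$. The majorant \eqref{global} becomes $e^{CN}$. The majorant \eqref{local} becomes at most $C\sum_kC^k(C')^{2k+3}/k!$, which is finite and independent of $N$. \qed

\medskip
{\bf Proof of (c).} We treat the series built from $\wt V$; the proof for $G_\mu(z)$ is the same. Each has the form $\wt\Gamma_1(z)Y\wt\Gamma_2(z)^{-1}$ with $|z|\leq R$, where $Y$ is $1$ or $\wt G_\mu$. The generators $\wt V_1$, $\wt V_2$ of $\wt\Gamma_1$, $\wt\Gamma_2$ are each equal either to $\wt V$, or to $\wt V$ with the terms involving cell $j$ deleted. With $\delta_s(A)=-i(\wt V_1(s)A-A\wt V_2(s))$ we have
$$
\wt\Gamma_1(z)Y\wt\Gamma_2(z)^{-1}=\sum_{n\geq0}z^n\int_{0<s_1<\cdots<s_n<1}\delta_{zs_1}\cdots\delta_{zs_n}(Y)\,ds_1\cdots ds_n .
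$$
Let $I_k$ be the set of cells $i$ with $|i-j|\leq k+1$. The operator $Y$, and all terms in which $\wt V_1$ and $\wt V_2$ differ, are supported in $I_0$.

Suppose $A$ is a monomial supported in $I_k$. Terms of $\wt V$ supported outside $I_k$ commute with $A$, so they cancel in $\delta_s(A)$. The remaining terms are of two kinds.
\begin{itemize}
\item[-] Terms supported in $I_k$. They keep the support in $I_k$, and together they multiply the majorant by at most $p_k=2\sum_{i\in I_k}(J+2mX_i)$.
\item[-] The at most two bonds crossing the boundary of $I_k$. They enlarge the support to $I_{k+1}$, and together they multiply the majorant by at most $4J$.
\end{itemize}
Sort the terms of order $n$ by the number $k$ of steps of the second kind. The coefficients of $p_k$ increase with $k$, so we obtain the majorant
$$
\sum_{k\geq0}\sum_{n\geq k}\frac{R^n}{n!}\binom nk(4J)^kp_k^{\,n-k}=\sum_{k\geq0}\frac{(4JR)^k}{k!}\,e^{Rp_k}.
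$$
Since $I_k$ has at most $2k+3$ cells, this is of the form \eqref{local}. \qed

\end{document}
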